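# Deformation rings and computable power series

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

**1.1.** Let $X$ be a smooth separated scheme of finite type over a field $k$, and let $P$ be a torsor on $X$ under a smooth algebraic group $G$. Following Hinich and Schechtman [HS], we attach three functors on artinian rings to these data.

**Problem 1.** Deform the scheme $X$.

**Problem 2.** Deform $X$ and $P$ together.

**Problem 3.** Deform $P$ and leave $X$ unchanged.

The sheaves of infinitesimal automorphisms are the tangent sheaf $\mathcal A_1=\mathcal T_X$, the Atiyah algebra $\mathcal A_2$ of $P$, and the adjoint bundle $\mathcal A_3$. If $H^1(X,\mathcal A_i)$ is finite dimensional, Problem $i$ has a hull $R$ in the sense of [Sch]. If also $H^0(X,\mathcal A_i)=0$, then $R$ prorepresents it. In characteristic $0$ its continuous dual is then given by

$$R^*\cong H_0^{Lie}(R\Gamma^{Lie}(X,\mathcal A_i)). \tag{1}$$

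This was proved in [HS] for formally smooth $R$, and in [H], §5, in general.

Formula (1) does not say which rings arise. We answer this question when $k$ is a number field or a finite field. There is exactly one restriction: the equations of $R$ must be produced by an algorithm.

**1.2.** From now on $k$ is a number field or a finite field of characteristic $p$. Let $\Lambda$ be $k$ in the first case and the ring of Witt vectors of $k$ in the second. Deformations are taken over the category $\mathcal Art$ of local artinian $\Lambda$-algebras with residue field $k$.

Fix a monic polynomial $\mu\in\mathbb Z[s]$ and a root $\alpha\in\Lambda$ of $\mu$ whose image $\bar\alpha\in k$ is a simple root and generates $k$ over the prime field. Put $\Lambda_0=k$ in characteristic $0$ and $\Lambda_0=\mathbb Z[\alpha]$ in characteristic $p$. The group $G$, and in Problem 3 the scheme $X$, are understood to be given as smooth schemes of finite type over $\Lambda_0$.

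**Definition.** A complete noetherian local $\Lambda$-algebra $R$ with residue field $k$ is *computable* if

$$R\cong\Lambda[[t_0,\dots,t_{e-1}]]/(f_1,\dots,f_r),\qquad f_i=\sum_{\nu\in\mathbb N^e}c_{i,\nu}t^\nu, \tag{2}$$

where $c_{i,\nu}\in\Lambda_0$ and some algorithm computes $c_{i,\nu}$ from $i$ and $\nu$.

No bound is imposed on the size of the coefficients, on their denominators, or on the running time. The completed local ring at a $k$-point of any scheme of finite type over $\Lambda_0$ is computable.

**1.3.** Our result realizes all these rings using a single base variety.

**1.3.1. Theorem.** *There are a smooth projective scheme $\overline{\mathbf X}$ over $\mathbb Z$ with rational fibres, and an open subscheme $\mathbf X\subset\overline{\mathbf X}$ whose complement has codimension $2$ in each fibre, with the following property. For every $k$ as above and every complete noetherian local $\Lambda$-algebra $R$ with residue field $k$, the conditions below are equivalent.*

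*(i) $R$ is computable.*

*(ii) $R$ is a hull of Problem 1, 2 or 3 for some $X$, $G$, $P$.*

*(iii) There is a vector bundle $E$ of rank $3$ on $\mathbf X_k$, with associated $\mathrm{PGL}_3$-torsor $P$, such that $R$ prorepresents each of the following:*

- *Problem 1 for the variety $\mathbb P(E)$;*
- *Problem 2 for $(\mathbf X_k,P)$;*
- *Problem 3 for $P$.*

*In each of the three cases there are no nonzero infinitesimal automorphisms.*

The ring in (iii) is $R$ itself; no smooth parameters are added. The varieties $\mathbb P(E)$ are smooth, quasi-projective and rational, and they all have the same dimension. Over a number field the theorem lists all coalgebras that can appear in (1).

**1.3.2. Corollary.** *There is a smooth quasi-projective variety over $\mathbb Q$ whose universal deformation ring is noetherian and divergent. That is, after extending scalars to $\mathbb C$ and adding any number of smooth parameters, it is not the completion of an analytic local algebra.*

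**1.3.3. Corollary.** *None of the following questions about $Y=\mathbb P(E)$ can be decided by an algorithm whose input is a rank $3$ bundle $E$ on $\mathbf X_k$.*

*(a) For $k=\mathbb Q$: is $H^1(Y,\mathcal T_Y)=0$?*

*(b) For $k=\mathbb Q$, given that $H^0(Y,\mathcal T_Y)=0$ and $\dim H^1(Y,\mathcal T_Y)=1$: is $Y$ unobstructed?*

*(c) For $k=\mathbb F_p$: does $Y$ lift to a formal scheme over $\mathbb Z_p$?*

**1.4.** The variety $\mathbf X$ is not proper, and it cannot be. By Kuranishi's theorem [Ku], the hull of a compact complex manifold is convergent. Thus only a smaller class of rings occurs for proper varieties, and we do not determine that class. We make no finiteness claim about $H^2(X,\mathcal A_i)$, and no attempt to keep the dimension of $\mathbf X$ small.

**1.5.** The proof has an algebraic half and a geometric half.

In Section 2 we consider finite systems of polynomial identities in which each unknown is a polynomial in a prescribed subset of the variables. Such systems can run register machines. We construct one **universal system** $\Sigma$ such that every computable ring is the deformation ring of some solution of $\Sigma$.

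In Section 3 we turn a system into a configuration of points and lines in $\mathbb P^2$, each of which varies over its own locally closed subset of $(\mathbb P^1)^d$. An unknown will be independent of a variable because its domain is complete in that direction.

Section 4 constructs $\mathbf X$ from the combinatorics of this configuration and shows that it is rigid. Section 5 identifies deformations of configurations with deformations of bundles on $\mathbf X$. Section 6, which is independent of the others, proves that hulls are computable. The theorem and its corollaries are deduced in Section 7.

**1.6.** The closest earlier result is Vakil's Murphy's law [V]: every singularity of finite type over $\mathbb Z$ occurs, up to smooth parameters, in the deformation theory of smooth projective varieties. Vakil also asks for natural objects whose deformation spaces are not of this kind. His proof starts from Mnëv's universality theorem [Mn], [L], and the von Staudt constructions in Section 3 come from that source. Payne [P], using Klyachko's classification [Kl], realized incidence schemes by toric bundles of rank $3$. Our passage from configurations to bundles is modelled on his. The analogous inverse problem for representations of profinite groups was solved in [Do] and [EM].

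Equations with constraints on the variables come from Artin approximation; see [R], §5, for a survey. Gabrielov [G] and Becker [B] showed that they can force divergence. Expressing substitution by means of divided differences is a standard device in that subject. Undecidability results for power series solutions of differential equations go back to [DL]. Equations (3) below are equations with catalytic variables, as used for counting lattice walks; compare [BJ]. The example in 7.3 is a variant of Whitney's [W]. The form of Theorem 1.3.1 is suggested by Higman's theorem [Hg] that a finitely generated group embeds in a finitely presented one exactly when it is recursively presented.

## 2. Functional equations and register machines

### 2.1. Systems

**2.1.1. Definition.** A *system* $\Sigma$ consists of variables $u_1,\dots,u_d$, unknowns $y_1,\dots,y_m$, subsets $J_i\subset\{1,\dots,d\}$, and finitely many polynomials $F\in\mathbb Z[u,y]$. For a commutative ring $A$, the set $\Sigma(A)$ consists of all tuples of polynomials
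$$y_i\in A[u_j:j\in J_i]$$
such that $F(u,y)=0$ in $A[u]$ for each $F$.

For $\sigma\in\Sigma(k)$ and $A\in\mathcal Art$, let $\Sigma_\sigma(A)\subset\Sigma(A)$ be the set of solutions that reduce to $\sigma$.

We shall use other letters for variables and unknowns as well. The notation $F(x)$ shows the variables on which an unknown may depend.

**2.1.2. Definition.** Consider an operation $\Phi$, possibly only partially defined, that produces a polynomial from a tuple of polynomials over any ring $A$. We call $\Phi$ *definable* if there is a system with designated input unknowns and one output unknown such that, for every $A$ and every value of the input:

- if $\Phi$ is defined at this value, the system has exactly one solution with this input, and its output is the value of $\Phi$;
- otherwise it has no solution with this input.

Ring operations and multiplication by a variable are definable, and so is any composite of definable operations. An equation between definable expressions will always include the assertion that both sides are defined. Finitely many such equations can be replaced by a system with the same set of solutions, because the auxiliary unknowns are uniquely determined.

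**2.1.3. Lemma.** *Let $v$ be a variable and let $\varphi$ be an input which does not depend on $v$. Then*
$$F|_{v=\varphi}\qquad\text{and}\qquad \frac{F-F|_{v=\varphi}}{v-\varphi}$$
*are definable operations of $(F,\varphi)$.*

*Proof.* Impose $F=F_1+(v-\varphi)F_2$, where $F_2$ may depend on all variables of $F$ and $\varphi$, and $F_1$ on all of them except $v$. Division by the monic polynomial $v-\varphi$ shows that there is exactly one solution. $\square$

Simultaneous substitutions are also definable: first rename the variables to fresh ones, then substitute for them one at a time.

### 2.2. Machines

**2.2.1.** A *register machine* has finitely many registers, each holding a natural number, and finitely many states. These include an initial state and a halting state. Every state other than the halting one carries an instruction of one of two kinds:

- increase register $j$ by $1$ and pass to a specified state;
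- if register $j$ holds $0$, pass to one specified state; otherwise decrease it by $1$ and pass to another.

We use the following theorem ([SS]; [Mi], Ch. 11). For every partial recursive function $\gamma$ from $\mathbb N^a$ to $\mathbb N^b$ there is a register machine that computes it. Started with $c\in\mathbb N^a$ in its first $a$ registers and $0$ in the others, the machine halts if and only if $\gamma(c)$ is defined. It then holds $\gamma(c)$ in $b$ designated registers.

**2.2.2. Lemma.** *Let $\gamma$ be as above, $x=(x_1,\dots,x_a)$ and $v=(v_1,\dots,v_b)$. The operation*
$$\gamma_*:\ \sum_cF_cx^c\longmapsto\sum_cF_cv^{\gamma(c)},$$
*defined exactly when $\gamma(c)$ is defined for all $c$ with $F_c\ne0$, is definable.*

*Proof.* Take a machine for $\gamma$. Introduce a variable $\rho_j$ for each register and one more variable $z$, the clock. Regard the transitions as arrows between states. Attach to an arrow $\omega$ the operator $L_\omega$ given by
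$$H\mapsto\rho_jH,\qquad H\mapsto H|_{\rho_j=0},\qquad\text{or}\qquad H\mapsto\frac{H-H|_{\rho_j=0}}{\rho_j},$$
according as $\omega$ increases register $j$, finds it empty, or decreases it. These operators are definable. On a monomial in $\rho$, the operator $L_\omega$ performs the transition if it is allowed and gives $0$ otherwise.

For each state $\kappa$ take an unknown $H_\kappa(\rho,x,z)$, and impose

$$H_\kappa=\delta_{\kappa,\mathrm{initial}}\,F(\rho_1x_1,\dots,\rho_ax_a)+z\sum_{\omega:\kappa'\to\kappa}L_\omega(H_{\kappa'}). \tag{3}$$

Comparing powers of $z$, we see that (3) has a unique solution in $A[\rho,x][[z]]$, namely
$$H_\kappa=\sum F_c\,x^c\rho^{\,r(c,i)}z^i.$$
The sum runs over the pairs $(c,i)$ such that the run with input $c$ is in state $\kappa$ at time $i$, and $r(c,i)$ denotes the contents of the registers at that time.

Distinct pairs $(c,i)$ give distinct monomials, so nothing cancels. Hence all the $H_\kappa$ are polynomials if and only if the machine halts on every $c$ with $F_c\ne0$. In that case we obtain $\gamma_*F$ from $H_{\mathrm{halt}}$ by substituting the $v_j$ for the designated registers and $1$ for all other variables. $\square$

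**2.2.3. Proposition.** *Let $g$ be a partial computable function from $\mathbb N^a$ to $\mathbb Z[v_1,\dots,v_b]$. The operation*
$$g_*:\ \sum_cF_cx^c\longmapsto\sum_cF_c\,g(c),$$
*defined exactly when $g(c)$ is defined for all $c$ with $F_c\neq0$, is definable.*

*Proof.* Write $g(c)$ as a sum of signed monomials, with repetitions:
$$g(c)=\sum_{0\le j<\lambda(c)}(-1)^{\epsilon(c,j)}v^{\delta(c,j)}.$$
We can take $\lambda,\epsilon,\delta$ to be partial recursive, with $\lambda$ having the same domain as $g$, and with $\epsilon,\delta$ defined for $j<\lambda(c)$.

Lemma 2.2.2 produces $\sum F_cx^cy^{\lambda(c)}$. Its divided difference at $y=1$ is $\sum_c\sum_{j<\lambda(c)}F_cx^cy^j$. Apply Lemma 2.2.2 again to replace $x^cy^j$ by $w^{\epsilon(c,j)}v^{\delta(c,j)}$, and put $w=-1$. $\square$

### 2.3. The universal system

**2.3.1.** The map $\gamma(i,c)=2^i(2c+1)$ is a bijection $\mathbb N^2\to\mathbb N\setminus\{0\}$, and $\gamma(i,c)>c$. It identifies $\mathbb N$ with the set of finite words in the alphabet $\mathbb N$. The number $0$ is the empty word, and $\gamma(i,c)$ is the letter $i$ followed by the word $c$. For elements $\tau_0,\tau_1,\dots$ of a ring, put
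$$\tau^{[0]}=1,\qquad\tau^{[\gamma(i,c)]}=\tau_i\,\tau^{[c]}.$$

Fix a universal pair of partial computable functions
$$q(n,c)\in\mathbb Z,\qquad g(n,c)\in\mathbb Z[s,v],\qquad (n,c)\in\mathbb N^2.$$
This means that every pair of partial computable functions of $c$ with these targets equals $(q(n,\cdot),g(n,\cdot))$ for some $n$, and that $n$ can be computed from programs for the pair. Put $\tilde q(n,c)=q(n,c)x^c$.

The *universal system* $\Sigma$ has as unknowns a constant $\theta$ and polynomials $M(z)$, $T(w)$, $H(x)$, $K(x)$ in one variable each. Its equations are

$$M(zz')=M(z)M(z'), \tag{4}$$
$$H=1+\gamma_*\big(T(w)H(x)\big), \tag{5}$$
$$H=\tilde q_*\big(M(z)K(x)\big), \tag{6}$$
$$g_*\big(M(z)K(x)\big)\big|_{s=\theta}=0. \tag{7}$$

Here $\gamma_*$ sends $w^ix^c$ to $x^{\gamma(i,c)}$, while $\tilde q_*$ and $g_*$ send $z^nx^c$ to $\tilde q(n,c)$ and $g(n,c)$. By 2.1.2, 2.1.3 and 2.2, these equations amount to a system in the sense of 2.1.1.

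**2.3.2. Lemma.** *Let $n$ be such that every $q(n,c)$ is defined and nonzero in $k$. Suppose also that $g(n,0)$ is defined and that $g(n,0)(\bar\alpha,v)=0$ in $k[v]$. Then there is a unique $\sigma\in\Sigma(k)$ with $\theta=\bar\alpha$, $T=0$ and $M=z^n$.*

*For $A\in\mathcal Art$, the set $\Sigma_\sigma(A)$ consists of the elements $\theta\in\alpha+\mathfrak m_A$ and $T=\sum\tau_iw^i\in\mathfrak m_A[w]$ such that $g(n,c)$ is defined whenever $\tau^{[c]}\ne0$, and*

$$\sum_c\tau^{[c]}\,\frac{g(n,c)(\theta,v)}{q(n,c)}=0\quad\text{in }A[v]. \tag{8}$$

*Proof.* Write $M=\sum M_iz^i$. Equation (4) says that $M_i^2=M_i$ and that $M_iM_j=0$ for $i\ne j$. Since $M_n$ is a unit, $M=z^n$.

Equation (5) says that the coefficient of $x^c$ in $H$ is $\tau^{[c]}$. Only finitely many $\tau_i$ are nonzero and all are nilpotent, so this does define a polynomial. Equation (6) then has the unique solution $K=\sum\tau^{[c]}x^c/q(n,c)$, and (7) becomes the stated condition. The case $A=k$ gives the first assertion. $\square$

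**2.3.3. Theorem.** *For every computable $R$ there is $\sigma\in\Sigma(k)$ such that $R$ prorepresents $\Sigma_\sigma$.*

*Proof.* Take a presentation (2). Represent the coefficients, computably, as the values at $\alpha$ of polynomials $c_{i,\nu}(s)$. These have rational coefficients in characteristic $0$ and integer coefficients in characteristic $p$. For each word $c$ define a polynomial $G_c(s,v)$:

- for the empty word, $G_0=\mu(s)+\sum_{i=1}^rc_{i,0}(s)v^i$;
- if $c$ is a nonempty nondecreasing word in the letters $0,\dots,e-1$, and the letter $j$ occurs $\nu_j$ times, then $G_c=\sum_{i=1}^rc_{i,\nu}(s)v^i$;
- if $c$ consists of one letter $j\ge e$, then $G_c=v^{r+1+j}$;
- otherwise $G_c=0$.

Choose $n$ with $G_c=g(n,c)/q(n,c)$ for all $c$, taking $q(n,c)=1$ in characteristic $p$. The constant terms of the $f_i$ vanish in $k$, so Lemma 2.3.2 applies.

The coefficient of $v^0$ in (8) gives $\mu(\theta)=0$. Hence $\theta=\alpha$, because $\bar\alpha$ is a simple root. The other coefficients give
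$$f_i(\tau_0,\dots,\tau_{e-1})=0\quad(1\le i\le r),\qquad\tau_j=0\quad(j\ge e).$$
Thus $\Sigma_\sigma(A)=\operatorname{Hom}_\Lambda(R,A)$, naturally in $A$. $\square$

## 3. Configurations of points and lines

**3.1.** We shall use the following observation several times.

**Lemma.** *Let $A\in\mathcal Art$. Let $\rho:C\to C'$ be a morphism of $A$-schemes such that $\rho_*\mathcal O=\mathcal O$, both over $A$ and after reduction to $k$. If the reduction of an $A$-morphism $f:C\to N$ is $g_0\circ\rho_k$, then $f=g\circ\rho$ for a unique $g$ with reduction $g_0$.*

*Proof.* The map of spaces underlying $g$ must be that of $g_0$. The map of sheaves must be $\mathcal O_N\to f_*\mathcal O_C=g_*\mathcal O_{C'}$. This reduces to the map of sheaves of $g_0$, and so it defines a morphism of schemes. $\square$

### 3.2. Incidence data

Let $B=(\mathbb P^1_{\mathbb Z})^d$, with coordinates $u_1,\dots,u_d$, where $d\geq 1$. For $J\subset\{1,\dots,d\}$ let $B(J)$ be the open subscheme where $u_j\ne\infty$ for all $j\in J$. Then

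$$\Gamma(B(J)_A,\mathcal O)=A[u_j:j\in J]. \tag{9}$$

**3.2.1. Definition.** An *incidence datum* is a finite bipartite graph, whose two kinds of vertices are called *points* and *lines*, together with a *domain* $B_a\subset B$ for each vertex $a$. We require the following.

(a) Each of the $3d$ divisors $\{u_j=c\}$, $c\in\{0,1,\infty\}$, is the domain of exactly one line. All other domains have the form $B(J)$.

(b) Four points with domain $B$ are distinguished.

A *configuration* over $A$ is a collection of subbundles $V_a\subset\mathcal O^3$ on the schemes $(B_a)_A$, of rank $1$ for points and rank $2$ for lines. Whenever a point $a$ is adjacent to a line $b$, we require $V_a\subset V_b$ on $(B_a\cap B_b)_A$. A configuration is *framed* if the distinguished points are
$$o=(0:0:1),\quad\xi=(1:0:0),\quad\eta=(0:1:0),\quad\iota=(1:1:1).$$

**3.2.2. Proposition.** *For every system $\Sigma$ there is an incidence datum with the following property. Each $\sigma\in\Sigma(k)$ determines a framed configuration over $k$ whose functor of framed deformations is $\Sigma_\sigma$.*

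*Proof.* Move terms across each equation so that no minus signs remain, and introduce a new unknown, depending on all variables, for each subexpression. Zero can be named by $y=y+y$. Thus, without changing the solutions, we may assume that every equation has one of the forms

$$y_i=1,\qquad y_i=u_j,\qquad y_i=y_j+y_l,\qquad y_i=y_jy_l. \tag{10}$$

We now list the vertices, with their values over $k$, and find the framed deformations as we go. We write $(x,y)$ for $(x:y:1)$.

*The axis.* Take the frame, and a line $L$ with domain $B$ adjacent to $o$ and $\xi$. In every framed deformation $L$ is the line $y=0$.

*The unknowns.* For each $i$ take a point $p_i$ with domain $B(J_i)$, adjacent to $L$. Over $k$ its value is $(y_i,0)$, where $y_i$ is the component of $\sigma$. A deformation of $p_i$ still lies in the affine part of $L$. By (9), such deformations correspond exactly to liftings of $y_i$ to $A[u_j:j\in J_i]$.

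*The variables.* For each $j$ take a point $r_j$ with domain $B$, adjacent to $L$. Its value over $k$ is $(u_j,0)$, that is, the $j$-th projection $B\to\mathbb P^1=L$. By Lemma 3.1, a deformation of $r_j$ is this projection followed by an automorphism of $\mathbb P^1_A$.

Add three lines with domains $\{u_j=0\}$, $\{u_j=1\}$ and $\{u_j=\infty\}$. Make each adjacent to $r_j$ and $\eta$, and make them adjacent to $o$, $\iota$ and $\xi$ respectively. The frame determines these lines. Their incidence with $r_j$ says that the automorphism fixes $0$, $1$ and $\infty$. So $r_j=(u_j,0)$ in every framed deformation.

*The equations.* All further vertices have domain $\mathbb A^d$. Two points that are everywhere distinct lie on a unique line, and two lines that are everywhere distinct meet in a unique point. So adjoining such a join or intersection does not change the deformation functor.

In this way adjoin the diagonal $o\iota$, the line at infinity $\xi\eta$, their intersection $\delta=(1:1:0)$, and the point $(1,0)=L\cap\iota\eta$. Given a point $(x,0)$, joining it to $\eta$ gives the vertical line through it. This meets the diagonal in $(x,x)$, and joining $(x,x)$ to $\xi$ gives a horizontal line. Hence from $(x,0)$ and $(y,0)$ we can construct $(x,y)$.

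For each equation (10) we make the required constructions and add one edge:

| equation | incidence |
|---|---|
| $y_i=1$ | $p_i$ lies on the join of $\iota$ and $\eta$ |
| $y_i=u_j$ | $p_i$ lies on the join of $r_j$ and $\eta$ |
| $y_i=y_j+y_l$ | $(y_i,y_l)$ lies on the join of $p_j$ and $\delta$ |
| $y_i=y_jy_l$ | $(y_l,y_i)$ lies on the join of $o$ and $(1,y_j)$ |

In each join or intersection used, the two members are distinct for all finite values of the coordinates. No genericity of $\sigma$ is needed. Each incidence in the table is equivalent to its equation over any ring. $\square$

## 4. The universal variety

Fix an incidence datum. Note that no three vertices are pairwise adjacent, and that each vertex is non-adjacent to at least two others. All schemes in this section are defined over $\mathbb Z$, and codimensions are measured in the fibres.

### 4.1. A rigid model of the graph

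Let $S$ be the blow-up of $\mathbb P^2$ at the four points of the standard frame. Since $\mathrm{PGL}_3$ acts simply transitively on frames,
$$H^0(S_k,\mathcal T)=H^1(S_k,\mathcal T)=0.$$
Also $H^i(S_k,\mathcal O)=0$ for $i>0$. Let $\ell',\ell''$ be two of the exceptional curves. They are disjoint and have normal bundle $\mathcal O(-1)$.

Let $Q$ be the product of copies of $S$ indexed by the ordered pairs $(a,b)$ of distinct non-adjacent vertices. Define $Q_a\subset Q$ by requiring that every coordinate of index $(a,b)$ lie in $\ell'$ and every coordinate of index $(b,a)$ lie in $\ell''$. The following properties are immediate.

(Q1) $Q_a$ is smooth and projective, with geometrically connected fibres. It has codimension at least $4$. Its normal bundle is a sum of pullbacks of $\mathcal O_{\mathbb P^1}(-1)$, so it has no nonzero sections.

(Q2) If $a\ne b$ are non-adjacent, then $Q_a\cap Q_b=\emptyset$. In particular no three of the $Q_a$ meet.

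(Q3) If $a,b$ are adjacent, their conditions involve different factors. So $Q_a$ and $Q_b$ meet transversally, and their intersection is nonempty in each fibre.

### 4.2. Construction

Let $\overline B_a$ be the closure of $B_a$ in $B$. Put
$$\overline U=B\times Q,\qquad\overline C_a=\overline B_a\times Q_a,\qquad\partial=\bigcup_a(\overline B_a\setminus B_a)\times Q_a,$$
$$U=\overline U\setminus\partial,\qquad C_a=\overline C_a\cap U.$$

Of any two adjacent vertices, one is a point and so has $\overline B_a=B$. Therefore the $\overline C_a$ are smooth and pairwise transversal, and no three of them meet.

Let $\pi:\overline{\mathbf X}\to\overline U$ be the blow-up of the product of the ideals $I_a$ of the $\overline C_a$. Let $D_a=\pi^{-1}(\overline C_a)$, and put
$$\mathbf X=\pi^{-1}(U).$$

Étale locally on $\overline U$, the map $\pi$ is the product of an identity map and at most two blow-ups of an affine space at the origin. So $\overline{\mathbf X}$ is smooth and projective with rational fibres, and the $D_a$ are smooth transversal divisors. The complement of $\mathbf X$ is the union, over the vertices with domain of the form $B(J)$, of the sets $D_a\cap\{u_j=\infty\}$ with $j\in J$. Each of these has codimension $2$.

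**4.2.1. Lemma.** *(a) The projection $\rho_a:C_a\to B_a$ satisfies $\rho_{a*}\mathcal O=\mathcal O$ over every $A\in\mathcal Art$.*

*(b) If $a,b$ are adjacent, then $C_a\cap C_b=(B_a\cap B_b)\times(Q_a\cap Q_b)$.*

*(c) If $\mathcal F$ is a vector bundle on $\overline U_k$, then $H^i(U_k,\mathcal F)=H^i(\overline U_k,\mathcal F)$ for $i\le2$.*

*Proof.* The scheme $C_a$ is open in $B_a\times Q_a$. Its complement lies in the union of the sets $B_a\times(Q_a\cap Q_b)$ with $b\ne a$, and so has codimension at least $4$. Sections of vector bundles extend across it, and (a) follows from (Q1). Part (b) follows from (Q2). Part (c) holds because $\partial$ has codimension at least $5$ in a smooth variety. $\square$

**4.2.2. Lemma.** *Let $a\neq b$ and $i,j\in\{-1,0,1\}$. Over any base ring,*

$$R\pi_*\mathcal O(iD_a+jD_b)=I_a^{\max(0,-i)}I_b^{\max(0,-j)}. \tag{11}$$

*Moreover $R^q\pi_*\mathcal T_{\mathbf X}=0$ for $q>0$, and there is an exact sequence*

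$$0\to\pi_*\mathcal T_{\mathbf X}\to\mathcal T_U\to\bigoplus_a\mathcal N_{C_a/U}\to0. \tag{12}$$

*Proof.* By the local product description and the Künneth formula, it suffices to treat the blow-up of $\mathbb A^m$ at the origin, with $m\ge2$ and exceptional divisor $D=\mathbb P^{m-1}$.

Here $R\pi_*\mathcal O=\mathcal O$. The assertions about $\mathcal O(-D)$ and $\mathcal O(D)$ follow from the cohomology of $\mathcal O_D$ and $\mathcal O_D(-1)$. The assertion about $\mathcal T$ follows from the exact sequence
$$0\to\mathcal T\to\pi^*\mathcal T_{\mathbb A^m}\to\mathcal T_D(-1)\to0.$$
Indeed, by the Euler sequence $\mathcal T_D(-1)$ has no higher cohomology, and its sections form the tangent space of $\mathbb A^m$ at the origin. $\square$

### 4.3. Rigidity

**Proposition.** *We have $H^0(\mathbf X_k,\mathcal O)=k$ and $H^1(\mathbf X_k,\mathcal O)=H^2(\mathbf X_k,\mathcal O)=0$, and the same holds for $U_k$. Furthermore*
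$$H^0(\mathbf X_k,\mathcal T)=H^1(\mathbf X_k,\mathcal T)=0.$$

*Proof.* We work over $k$. The statements about $\mathcal O$ follow from (11) and 4.2.1(c). By 4.2.1(c) and the Künneth formula,
$$H^0(U,\mathcal T)=H^0(\mathbb P^1,\mathcal T)^{\oplus d},\qquad H^1(U,\mathcal T)=0.$$

Sections of $\mathcal N_{C_a/U}$ extend to $B_a\times Q_a$, as in 4.2.1. By (Q1) they are the same as sections of $\mathcal N_{B_a/B}$. This space is zero when $B_a$ is open. It is the tangent line $T_c\mathbb P^1$ when $B_a=\{u_j=c\}$.

By 3.2.1(a), the last map of (12) therefore induces on global sections the sum of $d$ copies of
$$H^0(\mathbb P^1,\mathcal T)\to T_0\mathbb P^1\oplus T_1\mathbb P^1\oplus T_\infty\mathbb P^1.$$
This map is bijective. The long exact sequence of (12) completes the proof. $\square$

## 5. Parabolic bundles and blow-ups

### 5.1. Parabolic bundles

**5.1.1. Definition.** A *parabolic bundle* over $A\in\mathcal Art$ is a vector bundle $\mathcal V$ of rank $3$ on $U_A$, together with subbundles $\mathcal V_a\subset\mathcal V|_{C_a}$ of rank $1$ for points and rank $2$ for lines. We require $\mathcal V_a\subset\mathcal V_b$ on $(C_a\cap C_b)_A$ whenever a point $a$ is adjacent to a line $b$.

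**5.1.2. Lemma.** *Zariski locally, $\mathcal V$ has a basis $e_1,e_2,e_3$ such that $\mathcal V_a=\langle e_1\rangle$ for points $a$ and $\mathcal V_b=\langle e_1,e_2\rangle$ for lines $b$.*

*Proof.* The only case needing an argument is a neighbourhood of a point of $C_a\cap C_b$. No other centre passes through such a point.

Choose a basis adapted to both subbundles on $C_a\cap C_b$. Lift it to $C_a$ with $e_1\in\mathcal V_a$, and lift it to $C_b$ with $e_1,e_2\in\mathcal V_b$. The two lifts agree on the scheme-theoretic intersection, so they glue on $C_a\cup C_b$. Finally lift the result to $U_A$. $\square$

**5.1.3.** Let $\mathcal E(\mathcal V)\subset\pi^*\mathcal V$ be the sheaf of sections whose restriction to each $D_a$ lies in the pullback of $\mathcal V_a$. In an adapted basis,

$$\mathcal E(\mathcal V)=\mathcal O\,e_1\oplus\mathcal O(-D_a)\,e_2\oplus\mathcal O(-D_a-D_b)\,e_3, \tag{13}$$

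where one or both divisors may be absent. Thus $\mathcal E(\mathcal V)$ is a vector bundle on $\mathbf X_A$, and its formation commutes with change of $A$.

**5.1.4. Proposition.** *Let $\mathcal V_0$ be a parabolic bundle over $k$, and let $E=\mathcal E(\mathcal V_0)$. For each $A\in\mathcal Art$, the functor $\mathcal E$ is an equivalence from the groupoid of deformations of $\mathcal V_0$ to the groupoid of deformations of $E$ on $\mathbf X_A$.*

*Proof.* Put $D=\sum_aD_a$. Formulas (11) and (13) give
$$\pi_*\big(\mathcal E(\mathcal V)(D)\big)=\mathcal V,$$
$$\pi_*\big(\mathcal E(\mathcal V)(D-D_a)\big)=\{s\in\mathcal V: s|_{C_a}\in\mathcal V_a\}\quad\text{for every vertex }a.$$

So an isomorphism $\mathcal E(\mathcal V)\to\mathcal E(\mathcal V')$ induces an isomorphism of parabolic bundles. Applying $\mathcal E$ to the latter recovers the original isomorphism, since the two agree outside the Cartier divisor $D$. Hence $\mathcal E$ is fully faithful, and the same is true over every open subset of $U$.

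Now let $U'\subset U_k$ be a small affine open subset with an adapted basis. By (13), on $\pi^{-1}(U')$ the bundle $\mathcal End\,E$ is a sum of line bundles $\mathcal O(iD_a+jD_b)$ with $|i|,|j|\le1$. By (11),
$$H^1(\pi^{-1}(U'),\mathcal End\,E)=0.$$
Thus any two deformations of $E$ over $A$ are isomorphic on $\pi^{-1}(U')$. Formula (13) supplies one that comes from a parabolic bundle. So every deformation of $E$ comes from a parabolic bundle locally on $U$. By full faithfulness these local parabolic bundles glue. $\square$

### 5.2. Bundles attached to configurations

A configuration $V$ defines a parabolic bundle: take $\mathcal V=\mathcal O_U^3$ and $\mathcal V_a=\rho_a^*V_a$. Write $E(V)=\mathcal E(\mathcal V)$.

**5.2.1. Theorem.** *Let $V$ be a framed configuration over $k$. The functor of framed deformations of $V$ is isomorphic to the functor of isomorphism classes of deformations of $E(V)$. Moreover $\operatorname{End}E(V)=k$.*

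*Proof.* By 5.1.4 we may work with parabolic bundles. Let $\mathcal V$ be a deformation over $A$. By 4.3 its underlying bundle has a trivialization lifting the given one over $k$. This trivialization is unique up to
$$\Gamma=\ker\big(\mathrm{GL}_3(A)\to\mathrm{GL}_3(k)\big).$$

Once it is chosen, $\mathcal V_a$ is a morphism from $(C_a)_A$ to the projective plane or its dual. The reduction of this morphism factors through $\rho_a$. By 3.1 and 4.2.1(a), $\mathcal V_a$ is the pullback of a unique deformation of $V_a$.

By 4.2.1(b) the map $C_a\cap C_b\to B_a\cap B_b$ is faithfully flat. Hence the incidence conditions on $U_A$ are equivalent to those on $B_A$. So the groupoid of deformations of $E(V)$ is the quotient by $\Gamma$ of the set of all deformations of the configuration $V$.

In such a deformation the four distinguished points are constant, by 3.1 applied to $B_A\to\operatorname{Spec}A$. An element of $\Gamma$ carries them to the standard frame, and it is unique up to a scalar. This proves the first assertion. It also shows that every automorphism of a deformation is a scalar. Applied to the trivial deformation over the dual numbers, this gives $\operatorname{End}E(V)=k$. $\square$

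## 6. Computability of formal moduli

**6.1. Theorem.** *If one of Problems 1–3 has a noetherian hull $R$, then $R$ is computable.*

By Corollary 1.3.3(a), no single algorithm finds $R$ from $X$, $G$ and $P$. The algorithm below uses a finite amount of extra information about $R$.

**6.2.** Choose a surjection $\Pi=\Lambda[[t_1,\dots,t_e]]\to R$. Let $\mathfrak n$ and $\mathfrak m$ be the maximal ideals of $\Pi$ and $R$. The function
$$h(n)=\operatorname{length}R/\mathfrak m^{n+1}$$
is a polynomial for large $n$, and so it is computable.

Let $I_1$ be the kernel of $\Pi\to R/\mathfrak m^2$, and let $\zeta_1$ be the versal deformation over $\Pi/I_1$. A *chain* is a finite or infinite sequence $(I_n,\zeta_n)$ beginning with $(I_1,\zeta_1)$, in which:

- $I_n\supset\mathfrak n^{n+1}$ is an ideal of $\Pi$ of colength $h(n)$, and $I_{n+1}+\mathfrak n^{n+1}=I_n$;
- $\zeta_n$ is a deformation over $\Pi/I_n$, and $\zeta_{n+1}$ reduces to a deformation isomorphic to $\zeta_n$.

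**6.2.1. Lemma.** *Every finite chain can be extended. For an infinite chain, put $I=\bigcap I_n$. Then $R\cong\Pi/I$ and $I_n=I+\mathfrak n^{n+1}$.*

*Proof.* By versality there are compatible maps $\varphi_n:R\to\Pi/I_n$ inducing the $\zeta_n$, with $\varphi_1$ the given projection. Each $\varphi_n$ is surjective modulo the square of the maximal ideal, and hence is surjective. Comparing lengths, we get isomorphisms
$$R/\mathfrak m^{n+1}\cong\Pi/I_n.$$
Passing to the limit proves the statements about infinite chains.

To extend a chain of length $n$, lift $\Pi\to\Pi/I_n\cong R/\mathfrak m^{n+1}$ to a map $\Pi\to R/\mathfrak m^{n+2}$. This map is surjective. Take its kernel for $I_{n+1}$ and the versal deformation for $\zeta_{n+1}$. $\square$

**6.2.2. Lemma.** *Some algorithm produces an infinite chain.*

*Proof.* The ring $\Pi/\mathfrak n^{n+2}$ is either finite or finite dimensional over a number field. We can list its ideals, compute their colengths and compare them.

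A deformation over one of its quotients is a smooth scheme of finite type, possibly with a torsor. It is described by finitely many polynomials, which give affine charts, gluing maps and the action of $G$. An isomorphism of its reduction with $\zeta_n$ is described in the same way.

A list of polynomials is such a description if and only if there are finitely many further polynomials satisfying explicit identities. These identities witness the gluing conditions, the Jacobian criterion for smoothness, the axioms of a torsor, and the invertibility of the relevant maps.

So we can search through all candidates for $(I_{n+1},\zeta_{n+1})$ together with their witnesses, and accept the first valid one. By 6.2.1 the search terminates, whatever choices were made earlier. $\square$

**6.3.** *Proof of Theorem 6.1.* Take the chain of 6.2.2 and generators $f_1,\dots,f_r$ of its ideal $I$. By the Artin–Rees lemma there is $N\ge1$ with $I\cap\mathfrak n^{N+1}\subset\mathfrak nI$. Choose polynomials $f_i^{(N)}\in\Lambda_0[t]$ congruent to $f_i$ modulo $\mathfrak n^{N+1}$. These are a finite amount of data.

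Suppose $f_i^{(n)}\in I_n$ has been found. Since $I_n=I_{n+1}+\mathfrak n^{n+1}$, a search finds a correction which turns it into an element $f_i^{(n+1)}\in I_{n+1}$. We take the correction to be a form of degree $n+1$ with coefficients in $\Lambda_0$. It is a form in $t_1,\dots,t_e$ in characteristic $0$, and in $p,t_1,\dots,t_e$ in characteristic $p$.

The limits $f_i'$ lie in $I$, and $f_i'-f_i\in I\cap\mathfrak n^{N+1}\subset\mathfrak nI$. By Nakayama's lemma the $f'_i$ generate $I$.

In characteristic $0$ this is a presentation (2). In characteristic $p$, replace $p$ in the correction forms by a new variable $t_0$, and add the relation $t_0-p$. The resulting series have computable coefficients in $\Lambda_0$. $\square$

## 7. Universal deformations

**7.1.** From now on $\mathbf X$ is the scheme of Section 4 for the incidence datum attached by 3.2.2 to the universal system $\Sigma$. It does not depend on $k$ or on $R$. For $\sigma\in\Sigma(k)$, let $E_\sigma$ be the bundle attached to the configuration of $\sigma$.

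**Proposition.** *If a complete noetherian local ring $R$ prorepresents $\Sigma_\sigma$, then $E=E_\sigma$ satisfies condition (iii) of Theorem 1.3.1.*

*Proof.* By 3.2.2 and 5.2.1, the ring $R$ prorepresents the deformations of $E$, and $\operatorname{End}E=k$.

We use a standard criterion. A morphism of deformation functors which is bijective on tangent spaces and injective on obstruction spaces is smooth. If both functors are prorepresentable, it is an isomorphism.

*Problem 3.* Consider the exact sequence
$$0\to\mathcal O\to\mathcal End\,E\to\mathcal A_3\to0.$$
By 4.3 we have $H^0(\mathcal A_3)=0$, and the map $H^i(\mathcal End\,E)\to H^i(\mathcal A_3)$ is bijective for $i=1$ and injective for $i=2$. So the deformation functor of $P$ is prorepresentable, and it coincides with that of $E$.

*Problem 2.* By 4.3, every deformation of $\mathbf X_k$ over $A$ is uniquely isomorphic to $\mathbf X_A$. Hence Problems 2 and 3 have the same functor. Since $\mathcal A_2$ is an extension of $\mathcal T$ by $\mathcal A_3$, we also have $H^0(\mathcal A_2)=0$.

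*Problem 1.* Let $f:Y=\mathbb P(E)\to\mathbf X_k$ be the $\mathbb P^2$-bundle associated with $P$. A deformation of $(\mathbf X_k,P)$ gives a deformation of $Y$. The corresponding map $\mathcal A_2\to Rf_*\mathcal T_Y$ is an isomorphism. Indeed, $f$ is locally a product, $H^0(\mathbb P^2,\mathcal T)=\mathfrak{pgl}_3$, and $\mathcal O$ and $\mathcal T$ have no higher cohomology on $\mathbb P^2$. Therefore $H^i(Y,\mathcal T_Y)=H^i(\mathbf X_k,\mathcal A_2)$ for all $i$, and the criterion applies again. $\square$

**7.2.** *Proof of Theorem 1.3.1.* The implication (i) $\Rightarrow$ (iii) follows from 2.3.3 and 7.1. The implication (iii) $\Rightarrow$ (ii) is clear, and (ii) $\Rightarrow$ (i) is Theorem 6.1. $\square$

**7.3.** *Proof of Corollary 1.3.2.* Let $\varphi(z)=3+\sum_{n\ge1}n!\,z^n$. The ring
$$R=\mathbb Q[[x,y,z]]\big/\big(xy(x+y)(x+(2+z)y)(x+\varphi(z)y)\big)$$
is computable, so it is the universal deformation ring of some $\mathbb P(E)$.

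Suppose that, over $\mathbb C$ and after adding smooth parameters, $R$ is the completion of the local ring of an analytic germ. The completion of an analytic local domain is a domain. So the germ has five smooth components, which meet along a smooth germ $Z$.

The ideals of the five components define five disjoint lines in the rank $2$ bundle $I_Z/I_Z^2$. Their cross-ratios are holomorphic functions on $Z$. Computed in the completion, two of these cross-ratios are $2+z$ and $\varphi(z)$. Thus $z$ is part of a holomorphic coordinate system on $Z$, and $\varphi(z)$ is holomorphic. This contradicts the divergence of $\varphi$. $\square$

**7.4.** *Proof of Corollary 1.3.3.* Take $\alpha=0$ and $\mu=s$. For $n$ as in Lemma 2.3.2, the solution $\sigma$ and transition matrices for $E_\sigma$ can be computed from $n$, since all our constructions are explicit. We reduce the halting problem to each of the three questions. Let $\mathsf M$ be a machine with empty input.

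(a) Choose $n$ such that $q(n,c)=1$ for all $c$ and
$$g(n,0)=s,\qquad g(n,2^j)=v^j\quad(j\ge1).$$
Let $g(n,1)$ be $0$ if $\mathsf M$ halts, and undefined otherwise. Let all other values be $0$.

In Lemma 2.3.2, equation (8) says that $\theta=0$ and $\tau_j=0$ for $j\ge1$. The element $\tau_0=\tau^{[1]}$ is arbitrary if $\mathsf M$ halts, and must vanish otherwise. By 7.1, the deformation ring of $Y$ is $\mathbb Q[[t]]$ in the first case and $\mathbb Q$ in the second. So $H^1(Y,\mathcal T_Y)=0$ exactly when $\mathsf M$ does not halt.

(b) Let $f(t)=t^{N+2}$ if $\mathsf M$ halts at step $N$, and $f=0$ if it never halts. The coefficients of $f$ are computable, uniformly in $\mathsf M$. Apply 2.3.3 and 7.1 to $R=\mathbb Q[[t]]/(f)$. The tangent space has dimension $1$, and $Y$ is unobstructed exactly when $\mathsf M$ does not halt.

(c) With the same $f$, take $R=\mathbb Z_p[[t]]/(t-p,f)$. This ring is $\mathbb Z/p^{N+2}$ if $\mathsf M$ halts at step $N$, and $\mathbb Z_p$ otherwise. So $Y$ lifts to a formal scheme over $\mathbb Z_p$ exactly when $\mathsf M$ does not halt. $\square$
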